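\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Cantor branch sets]{Cantor branch sets in all dimensions greater than three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every $n\ge 4$, a discrete and open mapping $S^n\to S^n$ whose branch set is a Cantor set. Such a mapping of degree $d$ exists if and only if $d\ge 7$, and the same holds for branch sets of each dimension $0\le k\le n-4$. The obstruction in low degrees is local: the branch set of a branched cover between $n$-manifolds has dimension $n-2$ at branch points of multiplicity at most five, and dimension at least $n-3$ at those of multiplicity six.
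\end{abstract}

\maketitle

\section{Introduction}

A \emph{branched cover} is a continuous, discrete and open mapping $f\colon M\to N$ between $n$-manifolds. Its \emph{branch set} $B_f$ consists of the points at which $f$ fails to be a local homeomorphism. Chernavskii \cite{Che} and V\"ais\"al\"a \cite{Vai} proved that $\dim B_f\le n-2$. This article concerns the opposite question: how small can a non-empty branch set be?

The question goes back to Church and Hemmingsen \cite{CH}, who asked in 1960 whether the branch set can be zero-dimensional when $n=3$; see \cite{DPT} for a recent account. For $n\ge5$ the expected value $n-2$ is known to fail. By the double suspension theorem of Edwards and Cannon \cite{Ed-susp,Can}, iterated suspensions of the universal covering of the Poincar\'e homology sphere are branched covers $S^n\to S^n$ with $\dim B_f=n-4$; see \cite{Hei,AP}. To our knowledge, the literature contains no example of codimension greater than four, and no zero-dimensional example for any $n\ge 4$. Heinonen and Rickman \cite{HR} built branched covers of $S^3$ whose branch sets contain wild Cantor sets, but these branch sets also contain arcs.

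Aaltonen and Pankka \cite{AP} found strong restrictions on small branch sets. They showed that the local monodromy group is perfect wherever $fB_f$ has local dimension less than $n-2$, and that this cannot happen if the local multiplicity is at most three. They also pointed out that Smith theory excludes Cantor branch sets for normal branched covers.

Our main theorem shows that, without normality, there is no positive lower bound for $\dim B_f$ in any dimension $n\ge4$.

\begin{Thm}\label{thm:main}
Let $n\ge 4$ and $d\ge 7$. There is a branched cover $f\colon S^n\to S^n$ of degree $d$ for which $B_f$ and $fB_f$ are Cantor sets. Each point of $fB_f$ has a single preimage, and the local monodromy at each branch point is the alternating group $\Alt(d)$.
\end{Thm}

The number seven is optimal. This follows from our second result, whose first part extends the theorem of Aaltonen and Pankka from multiplicity three to multiplicity five.

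\begin{Thm}\label{thm:low}
Let $f\colon M\to N$ be a branched cover between $n$-manifolds and $x\in B_f$. If the local multiplicity of $f$ at $x$ is at most five, then $B_f$ has local dimension $n-2$ at $x$. If it is six, then $B_f$ has local dimension at least $n-3$ at $x$.
\end{Thm}

Together the two theorems determine the degrees in which each codimension from four to $n$ occurs.

\begin{Cor}\label{cor:all}
Let $n\ge 4$ and $0\le k\le n-4$. A branched cover $f\colon S^n\to S^n$ of degree $d\ge1$ with $\dim B_f=k$ exists if and only if $d\ge 7$.
\end{Cor}

As in \cite{HR}, the mapping in Theorem \ref{thm:main} is assembled between the stages of nested sequences of compact submanifolds. Here, however, it must be an unbranched covering between consecutive stages. The difficulty is to achieve this in such a way that both the domain and the target are spheres once the nested intersections are collapsed to points. We use a generalization of Bing's doubling construction \cite{Bing} and of its spun version \cite{Ed-susp}, defined by a commutator condition in a fundamental group. We prove that all such sequences yield spheres, following the plan of Edwards' approximation theorem \cite{Ed}: first make the quotient map injective over $2$-skeleta, then shrink in codimension three. The commutator condition makes the first step possible even for $n=4$. A permutation argument, which needs seven letters, then shows that the condition can hold simultaneously in a manifold and in a non-normal covering of it. The use of wild Cantor sets to kill perfect groups is familiar from Cannon \cite{Can} and Daverman--Walsh \cite{DW}.

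The construction relies on the fact that homotopic graphs in an $n$-manifold are isotopic when $n\ge4$. It gives no information on $n=3$ or on the value $k=n-3$, and we do not claim that the mappings are quasiregular.

Section \ref{sec:pre} contains the preliminaries and Section \ref{sec:shrink} the shrinking theorem. Theorems \ref{thm:main} and \ref{thm:low} are proved in Sections \ref{sec:main} and \ref{sec:low}, and Corollary \ref{cor:all} in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

Permutations act on the right. We write $[g,h]=ghg^{-1}h^{-1}$, and $\ncl{S}$ denotes the normal closure of $S$.

\subsection{Normal neighborhoods and dimension}\label{sec:normal}

Let $f\colon M\to N$ be a branched cover between $n$-manifolds. The \emph{local multiplicity} $i(x,f)$ is the least $d$ for which $f$ is at most $d$-to-$1$ near $x$. The \emph{local dimension} of $B_f$ at $x$ is the least value of $\dim(B_f\cap U)$ over neighborhoods $U$ of $x$.

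Let $V$ be a sufficiently small open coordinate ball about $f(x)$, and let $U$ be the $x$-component of $f^{-1}V$. Then $f|_U\colon U\to V$ is proper, $x$ is the only preimage of $f(x)$ in $U$, and these sets $U$ form a neighborhood basis at $x$. Put $A=f(B_f\cap U)$ and $A'=U\cap f^{-1}A$. These relatively closed sets have the same dimension as $B_f\cap U$, and $U\setminus A'\to V\setminus A$ is a connected covering of degree $i(x,f)$; see \cite{Vai}, \cite[Corollary 2.3]{CH} and \cite[Section I.4]{Ric}. The monodromy group of this covering can only decrease as $V$ shrinks. Its eventual value is the \emph{local monodromy} at $x$.

If $A$ is a closed subset of an open $n$-ball $B$ and $q\ge1$, then Alexander duality gives
\begin{equation}\label{eq:dual}
H_q(B\setminus A;\Z)\cong \check H_c^{\,n-q-1}(A;\Z)=0\qquad\text{whenever }\dim A\le n-q-2.
\end{equation}

\subsection{Cell-like maps}

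A continuous surjection $g$ from a closed manifold onto a metric space is \emph{cell-like} if each fiber contracts in each of its neighborhoods. The \emph{nondegeneracy set} of $g$ is the union of the fibers with more than one point. We use Edwards' $0$-Dimensional Shrinking Theorem \cite[Section 2]{Ed}; see also \cite[Section 23]{Dav}. It carries no restriction on $n$.

\begin{Thm}[Edwards]\label{thm:edwards}
Let $g\colon M\to X$ be a cell-like map of a closed $n$-manifold. Suppose that the nondegeneracy set has embedding dimension at most $n-3$ in $M$ and that its image has dimension at most $0$. Then $g$ is a uniform limit of homeomorphisms.
\end{Thm}

The first hypothesis holds if the nondegeneracy set misses the $2$-skeleta of a sequence of smooth triangulations with mesh tending to zero. Indeed, each of its compact subsets then lies in regular neighborhoods of the dual $(n-3)$-skeleta.

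\subsection{Handlebodies}

From here to the end of Section \ref{sec:main} we have $n\ge4$, and manifolds and embeddings are smooth, with corners rounded when necessary.

A \emph{handlebody} is an oriented $n$-manifold obtained from a ball by attaching finitely many $1$-handles. A \emph{double} is a connected sum of $s\ge0$ copies of $S^1\times S^{n-1}$, that is, the double of a handlebody. Both classes are closed under finite connected coverings, and a simply connected double is $S^n$.

Spin structures serve only to keep track of framings. An embedding between spin $n$-manifolds is \emph{spin} if it preserves the orientation and, up to isomorphism, the spin structure. We need three standard facts.

\smallskip
(H1) \emph{Let $N$ be a spin handlebody and $Y$ a connected spin $n$-manifold. Every homomorphism $\pi_1N\to\pi_1Y$ is induced by a spin embedding $N\to\interior Y$. Two spin embeddings inducing conjugate homomorphisms are ambient isotopic. Removing the image does not change $\pi_1Y$.}

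For the core graphs this is general position. The core of each $1$-handle then has two framings, since $\pi_1SO(n-1)=\Z_2$, and the spin structure selects one of them.

\smallskip
(H2) \emph{Every basis of the fundamental group of a handlebody comes from a decomposition into a ball and $1$-handles. Every isomorphism between the fundamental groups of two spin doubles is induced by a spin diffeomorphism.}

Indeed, Nielsen transformations are realized by sliding, permuting and reversing handles. The twists along the spheres $\{\mathrm{pt}\}\times S^{n-1}$ act trivially on the fundamental group and transitively on the spin structures.

\smallskip
Call a finite sequence in a free group \emph{primitive} if each term belongs to a basis of the quotient by the preceding terms. These quotients are free by induction.

\smallskip
(H3) \emph{Surgery on a double along disjoint loops representing a primitive sequence yields a double, whose fundamental group is the quotient by the sequence.}

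By (H2) and general position, the first loop may be taken to be $S^1\times\{\mathrm{pt}\}$ in a summand. The surgery removes that summand, and we continue by induction. We always use the framing for which the spin structure extends over the surgery.

\subsection{Fillings}\label{sec:fill}

Let $N$ be a spin handlebody and $K$ a normal subgroup of $\pi_1N$ with free quotient. A \emph{filling} of $(N,K)$ is a compact manifold $H$ with $\partial H=\partial N$ such that $N\cup H$ is a double, the spin structure of $N$ extends over $N\cup H$, and $\pi_1N\to\pi_1(N\cup H)$ is onto with kernel $K$. Note that $\pi_1H\cong\pi_1(N\cup H)$, and that this group is generated by loops in $\partial H$.

\begin{Lem}\label{lem:fill}
A filling of $(N,K)$ exists, and it is unique up to a diffeomorphism fixing the boundary.
\end{Lem}

\begin{proof}
By \cite[Proposition I.2.12]{LS}, $\pi_1N$ has a basis $\mu_1,\dots,\mu_r,\nu_1,\dots,\nu_s$ with $K=\ncl{\mu_1,\dots,\mu_r}$. Let $-N$ be a copy of $N$ with the opposite orientation. By (H3), surgery on $-N$ along the $\mu_l$ gives a filling.

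Given two fillings $H$ and $\tilde H$, (H2) provides a spin diffeomorphism $N\cup H\to N\cup\tilde H$ inducing the identity of $\pi_1N/K$. By (H1) it is isotopic to one which is the identity on $N$.
\end{proof}

We give each filling a fixed model of this form. Thus $N$ consists of a ball, $r$ copies of $S^1\times D^{n-1}$, one $1$-handle joining each copy to the ball, and $s$ further $1$-handles on the ball. In $H$ the $l$th copy is replaced by $D^2\times S_l$, where $S_l=\partial D^{n-1}$.

The foot of the $1$-handle on $D^2\times S_l$ lies over a small cap of $S_l$. For a point $p\in S_l$ and a closed $(n-2)$-disc $\Delta\subset S_l$, both outside this cap, we call $D^2\times\{p\}$ a \emph{meridian disc} and $D^2\times\Delta$ a \emph{slab} of $H$. The loops $\mu_l=\partial D^2\times\{p\}$ are the \emph{meridians} of $H$.

\section{A shrinking theorem}\label{sec:shrink}

Let $H$ be a filling of $(N,K)$, and let $H_0,H_1\subset\interior H$ be disjoint embedded copies of fillings of some other pairs. Put
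\[
Y=(N\cup H)\setminus\interior(H_0\cup H_1),
\]
and let $\Pi_j\subset\pi_1Y$ be the normal closure of the meridians of $H_j$. We say that $(H_0,H_1)$ is \emph{clasped} in $H$ if
\begin{itemize}
\item[(C1)] $\pi_1H_j\to\pi_1H$ is trivial for $j=0,1$, and
\item[(C2)] each meridian of $H$ belongs to $[\Pi_0,\Pi_1]$.
\end{itemize}

A \emph{clasped system} is a family of fillings $H_w\subset S^n$, indexed by the finite words $w$ in $\{0,1\}$, such that $(H_{w0},H_{w1})$ is clasped in $H_w$ for every $w$. Its \emph{quotient} $\pi\colon S^n\to X$ collapses to a point each set $\bigcap_k H_{\omega_1\cdots\omega_k}$, where $\omega\in\{0,1\}^{\mathbb N}$. These sets are the components of a compact set, so $X$ is compact and metrizable. Their images form a Cantor set $C\subset X$. The sets $\pi H_w$ form neighborhood bases at the points of $C$, and their diameters tend to zero as the length $|w|$ grows.

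\begin{Thm}\label{thm:shrink}
For $n\ge4$, the quotient of a clasped system is homeomorphic to $S^n$.
\end{Thm}

We first turn (C2) into geometry. Let $I=[0,1]$. A \emph{clasp} in $D^2\times I$ is a pair of arcs hooked once through each other, the \emph{lower} arc having both ends on $D^2\times\{0\}$ and the \emph{upper} arc both ends on $D^2\times\{1\}$. We take the lower arc in $D^2\times[0,\frac34)$ and vertical over $[0,\frac14]$, and the upper arc in $D^2\times(\frac14,1]$ and vertical over $[\frac34,1]$.

A clasp is the rational tangle with two crossings, so a disc splits it into two balls, each containing one unknotted arc. The fundamental group of its complement is free on meridians $t$ and $t'$ of the lower and upper arc, and $\partial D^2$ represents $[t,t']$.

\begin{Lem}\label{lem:position}
Let $(H_0,H_1)$ be clasped in $H$. For each $l$, let $Z_l=D^2\times\Delta_l$ be a slab with a given parametrization $\Delta_l=I\times D^{n-3}\subset S_l$. Then there is a diffeomorphism $u$ supported in $\interior H$ such that
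\[
u(H_j)\cap Z_l=T_l^j\times D^{n-3}\qquad(j=0,1),
\]
where $T_l^0$ and $T_l^1$ are thin tubular neighborhoods of the lower and upper arcs of finitely many clasps placed side by side in $D^2\times I$. Each component of $T_l^j\times D^{n-3}$, with its product structure $D^2\times(\text{arc}\times D^{n-3})$, is a slab of $u(H_j)$.
\end{Lem}

\begin{proof}
By (C2), each meridian $\mu_l$ of $H$ can be written in $\pi_1Y$ as
\[
\mu_l=\prod_k\,[y_{lk},z_{lk}],
\]
where $y_{lk}$ is conjugate to a meridian of $H_0$ or its inverse, and $z_{lk}$ to a meridian of $H_1$ or its inverse. Indeed, such commutators generate $[\Pi_0,\Pi_1]$, and $[y,z]^{-1}=[zyz^{-1},z^{-1}]$. Place one clasp in $D^2\times I$ for each factor. This defines $T_l^j$. Put
\[
T^j=\bigcup_l T_l^j\times D^{n-3},\qquad T=T^0\cup T^1,\qquad N^+=N\cup\bigcup_l Z_l\subset M=N\cup H.
\]

The $l$th copy of $S^1\times D^{n-1}$ in $N$ is a collar attached to the side $\partial D^2\times\Delta_l$ of $Z_l$. Hence $N^+$ is a handlebody. More precisely, the pair $(N^+,T)$ is obtained from a ball and disjoint standard pairs $(2D^2\times D^{n-2},D^2\times D^{n-2})$, one for each arc, by attaching $1$-handles away from $T$. The group $\pi_1(N^+\setminus T)$ is free on $\nu_1,\dots,\nu_s$ and on meridians $t_{lk},t'_{lk}$ of the arcs, chosen so that $\mu_l=\prod_k[t_{lk},t'_{lk}]$. Define $\alpha\colon\pi_1(N^+\setminus T)\to\pi_1Y$ by
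\[
\nu_i\mapsto\nu_i,\qquad t_{lk}\mapsto y_{lk},\qquad t'_{lk}\mapsto z_{lk}.
\]
On $\pi_1N$ this agrees with the homomorphism induced by $N\subset Y$.

There is a spin embedding $\iota\colon N^+\to M$ which satisfies $\iota^{-1}H_j=T^j$ and induces $\alpha$. To construct it, map the standard pairs onto disjoint slabs of $H_0$ and $H_1$, enlarged by outer collars. By reflecting the two factors we may prescribe both the orientation and the direction of the meridian. Then embed the remaining ball and the $1$-handles in $Y$, along disjoint arcs in the homotopy classes required by $\alpha$, and choose their framings so that $\iota$ is spin.

By (H1) in $Y$, we may assume that $\iota|_N$ is the inclusion. Since $\pi_1N\to\pi_1N^+$ is onto, $\iota$ and the inclusion $N^+\to M$ induce the same homomorphism. By (H1) in $M$, there is a diffeomorphism $u$ of $M$ for which $u\circ\iota$ is the inclusion. Then $u|_N=\id$ and $u(H_j)\cap N^+=T^j$. An adjustment in a thin collar makes $u$ the identity near $\partial H$.
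\end{proof}

In particular, $u(H_j)$ misses one slab over each $S_l$. The closure of the complement of these slabs in $H$ is a handlebody with the same fundamental group as $H$. Handlebodies are aspherical, so (C1) implies that
\begin{equation}\label{eq:null}
H_0\text{ and }H_1\text{ are contractible in }H.
\end{equation}

Fix now a clasped system. The \emph{descendants} of $H_w$ are the $H_v$ for which $v$ extends $w$, and $|v|$ is their \emph{level}. When we apply a diffeomorphism to the system, we keep the names $H_v$ for the images.

\begin{Lem}\label{lem:separate}
Given finitely many disjoint slabs of $H_w$, there is a diffeomorphism supported in $\interior H_w$ after which each descendant of sufficiently high level meets at most one of them.
\end{Lem}

\begin{proof}
We allow the slabs to be colored with $m$ colors and show, by induction on $m$, that each such descendant can be made to meet at most one color. The case $m=1$ is trivial.

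Since $\dim S_l\ge2$, we may choose the $\Delta_l$ so that the slabs of the first color lie over $(0,\frac14)\times D^{n-3}$ and all others over $(\frac34,1)\times D^{n-3}$. Apply Lemma \ref{lem:position}. Then $H_{w0}$ meets only the first color. The filling $H_{w1}$ misses that color, and it meets each remaining slab in a disjoint union of slabs of $H_{w1}$. These inherit $m-1$ colors, and the induction hypothesis applies in $H_{w1}$.
\end{proof}

\begin{Prop}\label{prop:small}
Let $L$ be the $2$-skeleton of a smooth triangulation of $S^n$, let $O$ be a neighborhood of $H_w$, and let $\varepsilon>0$. There is a diffeomorphism supported in $O$ after which each descendant of $H_w$ of sufficiently high level either misses $L$ or has diameter less than $\varepsilon$.
\end{Prop}

\begin{proof}
A filling is a regular neighborhood of the union of its spheres $\{0\}\times S_l$ and a graph. By transversality and the uniqueness of tubular neighborhoods, a diffeomorphism supported close to the filling makes it meet $L$ in finitely many meridian discs. We call this \emph{good position}.

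\emph{Step 1.} Put $H_w$ in good position, with meridian discs $D_i=D^2\times\{p_i\}$. Since $n-3\ge1$, we may choose the $\Delta_l$ so that $p_i=(\frac78,q_i)$, where the points $q_i$ belonging to one sphere are centers of disjoint closed discs $\beta_i\subset\interior D^{n-3}$. Apply Lemma \ref{lem:position}. Then $H_{w0}$ misses $L$. Define
\[
V=\overline{H_w\setminus\textstyle\bigcup_l\bigl(D^2\times[0,\frac14]\times D^{n-3}\bigr)},\qquad
B_i=D^2\times[\tfrac14,1]\times\beta_i,
\]
and let $V_0$ be the closure of $V\setminus\bigcup_iB_i$.

Both $V$ and $V_0$ arise from $H_w$ by deleting one slab over each sphere. They are therefore handlebodies with the same fundamental group as $H_w$. The ball $B_i$ meets $V_0$ in an $(n-1)$-ball $\Phi_i\subset\partial V_0$, and $V_0\cap L=\emptyset$. Moreover, $H_{w1}\subset V$, and the components of $H_{w1}\cap B_i=T_l^1\times\beta_i$ are slabs of $H_{w1}$.

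Choose disjoint open discs $U_i\supset[\frac14,1]\times\beta_i$ in the spheres, and put $O_i=\interior D^2\times U_i$. The pair $(O_i,O_i\cap L)$ is diffeomorphic to $(\R^n,\R^2)$.

\emph{Step 2.} By Lemma \ref{lem:separate} we may assume that, for some $k\ge|w|+2$, each descendant $H_v$ of $H_{w1}$ of level $k$ meets at most one component of $H_{w1}\cap\bigcup_iB_i$. Put these $H_v$ in good position, with supports so close to them that this property persists.

In each $H_v$ apply Lemma \ref{lem:position}, with the meridian discs $H_v\cap L$ lying over $(\frac34,1)\times D^{n-3}$. Then $H_{v0}$ misses $L$, and $H_{v1}$ misses one slab over each sphere of $H_v$. The rest of that sphere is an open disc. Its compact subsets can be compressed towards a tree which joins the cap to the marked points, keeping the marked points fixed. Combining this with the radial contraction of $H_v$, we find a graph $\Gamma_v\subset\interior H_v$ with the following property.
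\begin{itemize}
\item[$(*)$] $H_{v1}$ can be moved into any neighborhood of $\Gamma_v$ by a diffeomorphism which is supported in $H_v$ and maps $L$ onto itself.
\end{itemize}
We take $\Gamma_v$ transverse to the $\Phi_i$.

\emph{Step 3.} Consider those $H_v$ which meet $L$. Such an $H_v$ meets exactly one component $Z$ of $H_{w1}\cap\bigcup_iB_i$, say $Z\subset B_{i(v)}$. By (C1), $H_{w1}$ lifts to the universal cover of $V$. Since $Z$ is connected, the lift of $\Gamma_v$ meets only one lift of $B_{i(v)}$, and no lift of any other $B_i$. The universal cover of $V_0$ is contractible, so it deformation retracts onto the corresponding lift of $\Phi_{i(v)}$. Hence $\Gamma_v\cap V_0$ is homotopic in $V_0$ into $\Phi_{i(v)}$, with its intersection with $\partial V_0$ fixed.

The graphs $\Gamma_v$ are disjoint and $n\ge4$. By general position, there is thus a single isotopy of $V_0$, fixed near $\partial V_0$, which carries each $\Gamma_v$ into $O_{i(v)}$. Extended by the identity, it fixes $L$. Follow it by radial contractions which are compactly supported in the $O_i$ and preserve $L$. We obtain a diffeomorphism $h$, supported in $H_w$, with $hL=L$ and $\diam h\Gamma_v<\varepsilon$ for the words $v$ under consideration.

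Finally, use $(*)$ to move each of the corresponding $H_{v1}$ so close to $\Gamma_v$ that $\diam hH_{v1}<\varepsilon$, and then apply $h$. All other descendants of $H_w$ of level $k+1$ miss $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shrink}]
Let $\mathcal F$ be the uniform closure of the set of maps $\pi\circ h\colon S^n\to X$, where $h$ is a diffeomorphism of $S^n$. It is a complete metric space of surjections. For a compact set $A\subset X\setminus C$, a $2$-skeleton $L$ and $\varepsilon>0$, let
\[
\mathcal U(A,L,\varepsilon)=\{g\in\mathcal F:\ \diam g^{-1}(x)<\varepsilon\text{ for all }x\in A\cup gL\}.
\]
This set is open by compactness.

It is also dense. Given $h$, choose $\delta>0$ so that $h^{-1}$ maps sets of diameter less than $\delta$ to sets of diameter less than $\varepsilon$. Fix a large $k$. Apply Proposition \ref{prop:small}, with $hL$ and $\delta$, to all $H_w$ of level $k+1$, using disjoint neighborhoods contained in the fillings of level $k$. If $u$ is the resulting diffeomorphism, then $\pi\circ u^{-1}\circ h$ belongs to $\mathcal U(A,L,\varepsilon)$. Its distance from $\pi\circ h$ is at most $\max_{|w|=k}\diam\pi H_w$.

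By Baire's theorem, there is $g\in\mathcal F$ whose nondegeneracy set maps into $C$ and misses the $2$-skeleta of a sequence of triangulations with mesh tending to zero.

It remains to see that $g$ is cell-like. Let $x\in C$ and let $O$ be a neighborhood of $g^{-1}(x)$. Choose three consecutive fillings $H_w\supset H_{w'}\supset H_{w''}$ containing $\pi^{-1}(x)$, with $g^{-1}(\pi H_w)\subset O$. If $\pi\circ h$ is close enough to $g$, then
\[
g^{-1}(x)\subset h^{-1}H_{w''}\subset h^{-1}H_{w'}\subset O.
\]
By \eqref{eq:null}, $g^{-1}(x)$ contracts in $O$. Theorem \ref{thm:edwards} now applies to $g$, and so $X$ is homeomorphic to $S^n$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We construct two clasped systems, one of which covers the other between consecutive levels. Fix $d\ge7$ and put $\Omega=\{1,\dots,d\}$. For a group $\Gamma$ with a homomorphism $\rho\colon\Gamma\to\Alt(d)$, we write $iw$ for the image of $i\in\Omega$ under $\rho(w)$. We denote the stabilizer of $i$ by $\Gamma^{(i)}$ and put $\Gamma'=\Gamma^{(1)}$.

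Let $E$ be the free group on $e_3,\dots,e_d$, with $\rho(e_j)=(1\;2\;j)$. Then $\rho$ is onto. Let $E_0$ and $E_1$ be copies of $E$, and extend $\rho$ to $E_*=E_0*E_1$. The subgroup $[E_0,E_1]$ is normal in $E_*$. Put
\[
P_i=\bigl[\ncl{E_0^{(i)}},\ncl{E_1^{(i)}}\bigr],
\]
with normal closures taken in $E_*^{(i)}$. The next lemma is the source of condition (C2) in both systems.

\begin{Lem}\label{lem:seven}
There is a homomorphism $\chi\colon E\to[E_0,E_1]$ with $\rho\circ\chi=\rho$ and $\chi(E')\subset P_1$.
\end{Lem}

\begin{proof}
Each $E_j$ is transitive on $\Omega$, so $E_*=E_*^{(i)}E_j$. It follows that $w^{-1}P_iw=P_{iw}$ for all $w\in E_*$. Let $E_*$ act on the set $\Lambda$ of right cosets of $P_1$. The \emph{blocks} $\Lambda_i=\{P_1w:1w=i\}$ are permuted according to $\rho$. An element fixes $\Lambda_i$ pointwise if and only if it belongs to $P_i$.

Let $S\subset\Omega$ have five elements. Since $\Alt(S)$ is perfect, each of its elements is the image of a product of commutators $[x,y]$ with $x\in E_0$, $y\in E_1$ and $\rho(x),\rho(y)\in\Alt(S)$. This product lies in $P_i$ for every $i\notin S$. Choose in this way an element $u$ over $(1\;2\;3)$ with $S=\{1,2,3,4,5\}$, and an element $v$ over $(1\;2\;4)$ with $S=\{1,2,3,4,6\}$.

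For $i\ge5$, both $u$ and $v$ preserve $\Lambda_i$, and at least one of them fixes it pointwise. Hence $t=[u,v]$ is supported in $\Lambda_1\cup\dots\cup\Lambda_4$. The permutation $\rho(t)$ is a product of two disjoint transpositions. Since $d\ge7$, a conjugate $t'$ of $t$ is supported in $\Lambda_4\cup\dots\cup\Lambda_7$. Put $p=4t\in\{1,2,3\}$ and $q=4t'\in\{5,6,7\}$.

Let $s$ be the involution of $\Lambda$ which equals $t'$ on $\Lambda_4$, equals $t'^{-1}$ on $\Lambda_q$, and is the identity elsewhere. It agrees with $t'$ on the support of $t$. Therefore, as permutations of $\Lambda$,
\[
\gamma:=t^{-1}t'^{-1}t\,t'=(t^{-1}st)\,s.
\]
The two factors on the right are involutions. They exchange $\Lambda_q$ with $\Lambda_p$ and with $\Lambda_4$, respectively, and fix everything else. Thus $\gamma$ permutes three blocks cyclically, has order three on $\Lambda$, and fixes the other blocks pointwise. The conjugates of $\gamma$ have the same properties, lie in $[E_0,E_1]$, and realize every $3$-cycle of $\Omega$.

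Let $\gamma_3$ be such a conjugate over $(1\;2\;3)$. For $j\ge4$, let $\eta_j$ be such a conjugate over a $3$-cycle which takes $3$ to $j$ and fixes $1$ and $2$. Put $\gamma_j=\eta_j^{-1}\gamma_3\eta_j$. Then $\rho(\gamma_j)=(1\;2\;j)$, and all the $\gamma_j$ agree on $\Lambda_1$. Identify $\Lambda_1$ with $\Lambda_2$ by $\gamma_3$, and with $\Lambda_j$ by $\gamma_j^2$ for $j\ge3$. Then $\Lambda=\Omega\times\Lambda_1$, and $\gamma_j$ acts as $(1\;2\;j)\times\id$.

Define $\chi(e_j)=\gamma_j$. If $e\in E'$, then $\chi(e)$ acts as $\rho(e)\times\id$ and so fixes $\Lambda_1$ pointwise. Hence $\chi(e)\in P_1$.
\end{proof}

For $m\in\{0,d-1\}$ define free groups
\[
F_m=E*\langle a_1,\dots,a_m\rangle,\qquad F_*=E_**\langle a_1,\dots,a_m\rangle,\qquad\rho(a_k)=1.
\]
We suppress the dependence of $F_*$ on $m$. Each of these is the fundamental group of a wedge of circles, and $\rho$ defines a $d$-fold covering graph with vertex set $\Omega$. Let $a_k[i]$ be the loop over $a_k$ at the vertex $i$. For an element $w$, let $w[i]$ be the word in the letters $a_k[j]$ read along the lift of $w$ from $i$, all other edges being ignored. The ignored edges form a connected subgraph containing all vertices. Hence $w\mapsto w[1]$ identifies both $F_m'/\ncl{E'}$ and $F_*'/\ncl{E_*'}$ with the free group on the $a_k[j]$.

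Consider the free groups
\[
Q=\langle a_1,\dots,a_m\rangle,\qquad R=\bigl\langle\, a_k[j]\ \big|\ a_k[1]=a_k[2]\text{ for }1\le k\le m\,\bigr\rangle.
\]
Let $K_m$ and $K_*$ be the kernels of the projections of $F_m$ and $F_*$ onto $Q$. Let $J_m$ and $J_*$ be the kernels of the projections $w\mapsto w[1]$ of $F_m'$ and $F_*'$ onto $R$.

As \emph{meridians} of $K_m$ we take $e_3,\dots,e_d$. As \emph{meridians} of $J_m$ we take the basis of $E'$ given by a maximal tree $\Theta$ of $E$-edges, together with the commutators $[a_k,e_3]$, which read $a_k[1]a_k[2]^{-1}$. In both cases the meridians are part of a basis and normally generate the kernel.

\begin{Lem}\label{lem:homs}
For $m\in\{0,d-1\}$ there are homomorphisms
\[
\psi\colon F_m\to F_*,\qquad\varphi_0\colon F_{d-1}\to F_*,\qquad\varphi_1\colon F_m\to F_*
\]
which commute with $\rho$ and have the following properties.
\begin{itemize}
\item[(a)] The map $\psi$ commutes with the projections onto $Q$ and $R$. Moreover, $\psi K_m\subset[\ncl{E_0},\ncl{E_1}]$ in $F_*$, and $\psi J_m\subset[\ncl{E_0'},\ncl{E_1'}]$ in $F_*'$.
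\item[(b)] The map $\varphi_j$ identifies $E$ with $E_j$. It maps its domain into $K_*$, and the stabilizer of $1$ into $J_*$.
\item[(c)] The images under $\varphi_0$ and $\varphi_1$ of the meridians of $K_{d-1}$ and $K_m$, suitably ordered, form a primitive sequence in $F_*$ with normal closure $K_*$. Those of $J_{d-1}$ and $J_m$ form a primitive sequence in $F_*'$ with normal closure $J_*$.
\end{itemize}
\end{Lem}

\begin{proof}
We first find elements $\delta_k\in K_m$, $1\le k\le m$, with $\rho(\delta_k)=1$ and
\begin{equation}\label{eq:delta}
\delta_k[1]=a_k[2]a_k[1]^{-1},\qquad\delta_k[2]=1,\qquad\delta_k[i]=1\text{ in }R\text{ for all }i.
\end{equation}
Write $a=a_k$. For $g\in\Alt(d)$ choose $e\in E$ over $g$ and put $a^g=eae^{-1}$, so that $a^g[i]=a[ig]$. Let $\sigma=(1\;2)(3\;4)$ and $\kappa_g=a^{g\sigma}(a^g)^{-1}\in K_m$. Then $\kappa_g[i]=a[ig\sigma]\,a[ig]^{-1}$. Choose $g,h\in\Alt(d)$ taking $(1,2,3,4)$ to $(1,5,3,4)$ and to $(6,5,3,4)$, respectively, and put $\delta_k=\kappa_g\kappa_h^{-1}$. The first two equations in \eqref{eq:delta} are immediate. For $i=3,4$ the two factors cancel. For every other $i$, each factor reads $1$ or $(a[2]a[1]^{-1})^{\pm1}$. This proves \eqref{eq:delta}.

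(a) Let $\theta\colon F_m\to F_m$ fix $E$ and send $a_k$ to $\delta_ka_k$. Let $\hat\chi\colon F_m\to F_*$ equal $\chi$ on $E$ and fix each $a_k$. Both commute with $\rho$ and with the projections, and we put $\psi=\hat\chi\circ\theta$. By \eqref{eq:delta},
\[
\theta(a_k)[1]=a_k[2]=\theta(a_k)[2].
\]
Thus $\theta([a_k,e_3])$ reads the trivial word, and so $\theta J_m\subset\ncl{E'}$. Also $\theta K_m\subset\ncl E$. Both inclusions in (a) now follow from Lemma \ref{lem:seven}.

(b) For $1\le k\le d-1$, choose $y_k\in E_1$ over a $3$-cycle taking $k$ to $d$. Choose $x_k\in E_0$ taking $1$ to $k$ and $2$ to a fixed point of $y_k$. Then choose $z_k\in E_0$ with $\rho(x_ky_kz_k)=1$. Let $\varphi_0$ identify $E$ with $E_0$ and send $a_k$ to $x_ky_kz_k$. Let $\varphi_1$ identify $E$ with $E_1$ and send $a_k$ to the word $\delta_k$, written with $E_1$ in place of $E$. The image of $\varphi_0$ lies in $E_*$, which gives (b) for $\varphi_0$. For $\varphi_1$ it follows from $\delta_k\in K_m$ and \eqref{eq:delta}.

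(c) The first claim holds because the images form a basis of $E_*$. For the second, we begin with the bases of $E_0'$ and $E_1'$. Killing them deletes, one at a time, the $E_j$-edges outside the copy $\Theta_j$ of $\Theta$. Now collapse $\Theta_0$. The quotient group is free on the $a_k[i]$ and on $c_1,\dots,c_{d-1}$, where $c_k$ is the path in $\Theta_1$ from $k$ to $d$. In this quotient an $E_0$-path is trivial, and an $E_1$-path depends only on its endpoints.

The lift of $x_ky_kz_k$ from $1$ therefore represents $c_k$, and its lift from $2$ is trivial. Hence $\varphi_0([a_k,e_3])$ represents $c_k$. Killing these $d-1$ elements leaves the free group on the $a_k[i]$. There $\varphi_1([a_k,e_3])$ represents $\delta_k[1]\delta_k[2]^{-1}=a_k[2]a_k[1]^{-1}$. These $m$ elements are part of a basis, and the final quotient is $R$.
\end{proof}

Fix a spin handlebody $N_m$ with fundamental group $F_m$. Let $N_m'\to N_m$ be the $d$-fold covering defined by $\rho$, with the lifted spin structure. Let $U_m$ and $U_m'$ be the fillings of $(N_m,K_m)$ and $(N_m',J_m)$ with the meridians chosen above. Their boundaries are related by the covering $\partial N_m'\to\partial N_m$.

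\begin{Prop}\label{prop:block}
For $m\in\{0,d-1\}$ there are decompositions
\[
U_m=W_m\cup H_0\cup H_1,\qquad U_m'=W_m'\cup H_0'\cup H_1',
\]
where $(H_0,H_1)$ is a clasped pair of copies of $(U_{d-1},U_m)$, where $(H_0',H_1')$ is a clasped pair of copies of $(U_{d-1}',U_m')$, and where $W_m$ and $W_m'$ are the closures of their complements. There is a $d$-fold covering $W_m'\to W_m$ with monodromy group $\Alt(d)$ which restricts to the given coverings on all three boundary components.
\end{Prop}

\begin{proof}
Let $D$ be a spin double with fundamental group $F_*$. By (H1), choose disjoint spin embeddings of $N_m$, $-N_{d-1}$ and $-N_m$ in $D$ which induce $\psi$, $\varphi_0$ and $\varphi_1$. Let $W_m$ be the closure of the complement of their images.

Let $D'\to D$ be the $d$-fold covering defined by $\rho$, and let $W_m'$ be the preimage of $W_m$. The three homomorphisms commute with $\rho$. Hence the preimages of the three handlebodies are spin embedded copies of $N_m'$, $-N_{d-1}'$ and $-N_m'$, and $W_m'\to W_m$ has the required boundary values.

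In $D$, replace $-N_{d-1}$ and $-N_m$ by copies $H_0$ and $H_1$ of $U_{d-1}$ and $U_m$. By the construction of fillings, this is surgery along the images of the meridians. By Lemma \ref{lem:homs}(c) and (H3), the result is a spin double with fundamental group $Q$. By (a), its submanifold $N_m$ induces the projection $F_m\to Q$. Thus $W_m\cup H_0\cup H_1$ is a filling of $(N_m,K_m)$, and Lemma \ref{lem:fill} identifies it with $U_m$, fixing the boundary.

Condition (C1) follows from (b), since $\pi_1H_j$ is generated by loops in $\partial H_j$. The manifold $Y=N_m\cup W_m$ is $D$ with two handlebodies removed, so $\pi_1Y=F_*$. In this group $\Pi_j$ contains $\ncl{E_j}$, and the meridians of $U_m$ lie in $\psi K_m$. Hence (C2) follows from (a).

In $D'$, replace $-N_{d-1}'$ and $-N_m'$ by copies $H_0'$ and $H_1'$ of $U_{d-1}'$ and $U_m'$. The same argument applies, with $F_*'$, $R$, $J_m$ and $E_j'$ in place of $F_*$, $Q$, $K_m$ and $E_j$.
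\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $m=0$ the groups $Q$ and $R$ are trivial. Hence $N_0\cup U_0$ and $N_0'\cup U_0'$ are both $S^n$. Starting from $U_0$ and $U_0'$ and iterating Proposition \ref{prop:block}, we obtain clasped systems $(H_w)$ and $(H_w')$ in these spheres. Let $\pi\colon S^n\to X$ and $\pi'\colon S^n\to X'$ be their quotients, with Cantor sets $C$ and $C'$. By Theorem \ref{thm:shrink}, $X$ and $X'$ are $n$-spheres.

The set $X\setminus C$ is the union of $N_0$ and one copy of $W_0$ or $W_{d-1}$ for each word $w$. The set $X'\setminus C'$ is the corresponding union of their covering spaces. The coverings agree on common boundaries and define a $d$-fold covering
\[
f\colon X'\setminus C'\to X\setminus C.
\]
Extend $f$ by sending the point of $C'$ with address $\omega\in\{0,1\}^{\mathbb N}$ to the point of $C$ with the same address.

Then $f(\pi'H_w')=\pi H_w$ for every $w$. These sets form neighborhood bases at the points of $C'$ and $C$, so $f$ is continuous and open. Its fibers are finite. Thus $f$ is a branched cover of degree $d$, and each point of $C$ has a single preimage.

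Over each $\pi H_w\setminus C$, the covering has $d$ sheets and monodromy group $\Alt(d)$. Hence $f$ is not injective near any point of $C'$, and the local monodromy there is $\Alt(d)$. We conclude that $B_f=C'$ and $fB_f=C$.
\end{proof}

\section{Proof of Theorem \ref{thm:low}}\label{sec:low}

The first part uses the duality argument of Aaltonen and Pankka \cite{AP} in both the target and the domain, as they do for multiplicity three. The second part also uses the Schur multipliers of $\Alt(5)$ and $\Alt(6)$, which are cyclic of orders $2$ and $6$ \cite{Sch}.

\begin{proof}[Proof of Theorem \ref{thm:low}]
Suppose that $d=i(x,f)\le6$ and that $B_f$ has local dimension at most $n-3$ at $x$. In view of the Chernavskii--V\"ais\"al\"a theorem, it suffices to show that $d=6$ and that the local dimension equals $n-3$.

Take $V$, $U$, $A$ and $A'$ as in Section \ref{sec:normal}. We take $V$ so small that $\dim A$ is the local dimension and that the monodromy group $G\subset\Sym(d)$ is the local monodromy. Choose an open ball $B$ with $x\in B\subset U$. Then choose a smaller ball $V_1\subset V$ about $f(x)$ for which $U_1=U\cap f^{-1}V_1$ lies in $B$. Fix a base point in $U_1\setminus A'$, and let $G_1\subset G$ be its stabilizer.

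The group $\pi_1(V_1\setminus A)$ maps onto $G$, and the preimage of $G_1$ in it is $\pi_1(U_1\setminus A')$. Hence the composition
\[
\pi_1(U_1\setminus A')\to\pi_1(B\setminus A')\to G_1
\]
is onto. By \eqref{eq:dual}, the groups $\pi_1(V\setminus A)$ and $\pi_1(B\setminus A')$ are perfect. Therefore both $G$ and $G_1$ are perfect.

Since $x\in B_f$, the group $G$ is non-trivial, and so $d\,|G_1|=|G|\ge60$. Thus $G_1$ is a non-trivial perfect subgroup of $\Sym(d-1)$. This forces $d=6$, $G_1=\Alt(5)$ and $G=\Alt(6)$.

Suppose now that $\dim A\le n-4$. By \eqref{eq:dual}, the first two homology groups of $V\setminus A$ vanish. Hence $H^2(V\setminus A;\Z_3)=0$, and so is its subgroup $H^2(\pi_1(V\setminus A);\Z_3)$. The monodromy therefore lifts to a homomorphism
\[
\lambda\colon\pi_1(V\setminus A)\to\tilde G,
\]
where $\tilde G$ is the non-split central extension of $\Alt(6)$ by $\Z_3$.

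No proper subgroup of $\tilde G$ maps onto $G$, so $\lambda$ maps $\pi_1(V_1\setminus A)$ onto $\tilde G$. As above, the perfect group $\pi_1(B\setminus A')$ then maps onto the preimage $\tilde G_1$ of $G_1$. But every central extension of $\Alt(5)$ by $\Z_3$ splits, so $\tilde G_1\cong\Z_3\times\Alt(5)$ is not perfect. This contradiction shows that $\dim A=n-3$.
\end{proof}

\section{Application to branch sets of positive dimension}\label{sec:app}

The suspension of a branched cover $f\colon S^m\to S^m$ of degree $d\ge2$, where $m\ge2$, is a branched cover $S^{m+1}\to S^{m+1}$ of degree $d$. Its branch set is the suspension of $B_f$.

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $d\ge7$. Since $n-k\ge4$, Theorem \ref{thm:main} gives a branched cover of $S^{n-k}$ of degree $d$ whose branch set is a Cantor set. Suspending $k$ times, we obtain a branched cover of $S^n$ of degree $d$. Its branch set is the $k$-fold suspension of a Cantor set, which has dimension $k$.

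Conversely, suppose that $0\le\dim B_f\le n-4$. By Theorem \ref{thm:low}, $f$ has local multiplicity at least seven at every branch point. Hence its degree is at least seven.
\end{proof}

\end{document}
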